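# A short proof of Arnold diffusion for smooth systems of two and a half degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaloshin and Zhang proved that a cusp-generic time-periodic perturbation of a convex integrable system with two degrees of freedom has orbits visiting prescribed open sets along a net of resonances. We give a short proof of their theorem, valid in $C^r$ for $2\le r<\infty$. It uses no normal forms, invariant cylinders or hyperbolicity. The main ingredient is that, after adding a small random potential, every cohomology class in the region of interest has only finitely many semi-static orbits outside its Aubry set. Diffusion then follows from $C^0$ estimates of the action.

## 1. Introduction

In an integrable Hamiltonian system the actions never change. By KAM theory, most orbits of a slightly perturbed system still lie on invariant tori. With one and a half degrees of freedom these tori confine all the other orbits, but in higher dimension they do not separate the phase space. Arnold [Ar] found an example in which the actions drift by an amount independent of the size of the perturbation, and he conjectured that such drift is typical.

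For convex systems of two and a half degrees of freedom, a theorem to this effect was announced by Mather [Ma2] and proved by Kaloshin and Zhang [KZ]. We prove it here from the basic facts of Aubry–Mather theory, which are listed in Section 5.1.

### 1.1. Statement of the result

Let $\mathbb T=\mathbb R/\mathbb Z$, let $B^2\subset\mathbb R^2$ be the open unit ball, and let $H_0\in C^2(\mathbb R^2)$ satisfy $D^{-1}\mathrm{Id}\le\partial^2H_0\le D\,\mathrm{Id}$. We consider
$$H_\epsilon(\theta,p,t)=H_0(p)+\epsilon H_1(\theta,p,t).$$
Write $C^r=C^r(\mathbb T^2\times\overline{B^2}\times\mathbb T)$, and let $\mathcal S^r$ be its unit sphere. A vector $k=(\hat k,k_3)\in\mathbb Z^2\times\mathbb Z$ with $\hat k\ne0$ defines the resonant curve
$$S_k=\{p:\ k\cdot(\nabla H_0(p),1)=0\}.$$

**Theorem 1.1.** *Let $r\ge2$ be an integer and let $\mathcal P\subset B^2$ be a finite union of compact segments of resonant curves. There is an open dense set $\mathcal U=\mathcal U(\mathcal P)\subset\mathcal S^r$ with the following property. For any open sets $U_1,\dots,U_N$ that meet $\mathcal P$, there are*

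- *a lower semi-continuous function $\epsilon_0:\mathcal S^r\to[0,\infty)$, positive on $\mathcal U$, and*
- *a $C^r$ open and dense subset $\mathcal W$ of the cusp set $\mathcal V=\{\epsilon H_1:\ H_1\in\mathcal U,\ 0<\epsilon<\epsilon_0(H_1)\}$,*

*such that, whenever $\epsilon H_1\in\mathcal W$, there are times $0<T_1<\dots<T_N$ and an orbit $(\theta,p):[0,T_N]\to\mathbb T^2\times B^2$ of $H_\epsilon$ with $p(T_i)\in U_i$ for all $i$.*

**Remark.** This contains the main theorem of [KZ], which assumes in addition that $r\ge5$, that $\mathcal P$ is connected, and that the vectors $\hat k$ are primitive. The inclusion $\mathcal W\subset\mathcal V$ is written there as strict, which one can arrange by deleting a point.

The almost density theorem of [KZ] follows.

**Corollary 1.2.** *For every $\rho>0$ there are $\mathcal U$, $\epsilon_0$ and $\mathcal W$ as above such that, for $\epsilon H_1\in\mathcal W$, some orbit of $H_\epsilon$ is $\rho$-dense in $\mathbb T^2\times B^2\times\mathbb T$.*

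*Proof.* Non-resonant linear flows are minimal. So we can choose small balls $U_i$ and a time $T$ such that any choice of points $p_i\in U_i$ is $\rho/3$-dense in $B^2$, and every unperturbed orbit with $p\in U_i$ becomes $\rho/3$-dense in its torus within time $T$. Put a resonant segment in each $U_i$ and apply Theorem 1.1. Bound $\epsilon_0$ by a constant so small that orbits follow the unperturbed ones within $\rho/3$ for time $T$. ∎

### 1.2. Discussion of the result

**Relation with the proof of Kaloshin and Zhang.** Two difficulties account for most of [KZ].

- The variational mechanism of diffusion needs a non-degeneracy condition at each of a continuum of cohomology classes. In [KZ], as in [CY] and [BKZ], one places the Aubry sets on normally hyperbolic cylinders, deduces that the barrier functions form a Hölder family, and counts dimensions. Theorem 2.5 below gives the condition for all classes at once, with no information about the Aubry sets. This removes the need for cylinders and normal forms.
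- The path meets strong double resonances, where the averaged system is a general mechanical system on $\mathbb T^2$. We go around these points along auxiliary resonances. The double resonances on the detour can be treated with the explicit solutions of a pendulum.

The longer proof yields more than the theorem states: it describes invariant cylinders, and it follows $\mathcal P$ through the double resonances. We do not recover that information.

**Other results on a priori stable systems.** Related theorems are due to Cheng [Ch1, Ch2], Marco [Mar] and, in higher dimension, Cheng and Xue [CX]. They also rest on invariant cylinders.

A recent preprint of Gulkanov [Gu] treats analytic autonomous systems and does not cover the time-periodic case. It is the closest precedent for our Section 4.3. It too starts from a trigonometric polynomial and follows a polygonal route of new resonances, which crosses the old ones at nodes with small coupling. It then studies the nodes by normal forms and hyperbolic dynamics.

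**Sources of the method.** The variational framework is Mather's [Ma1], and the use of a finite cover goes back to Fathi [Fa]. Theorem 2.4 is essentially Bernard's [Be2, Proposition 0.10 and Theorem 0.12]. We include a proof, based on his method, because we want the orbit to stay in $B^2$. Proposition 3.4 is an analogue, for averaging, of the upper semi-continuity of Aubry sets due to Mather and Bernard [Be3].

In Theorem 2.5, the generic finiteness of the number of static classes is due to Bernard and Contreras [BC], who developed a convexity argument of Mañé [Mn]. Our Lemma 6.1 is a quantitative form of that argument, in the spirit of the isolation lemma of [MVV]. Random perturbations are used as in the theory of prevalence [HSY]. The simultaneous finiteness of the number of connecting orbits appears to be new.

### 1.3. Scheme of diffusion

Near a resonance $k$, the averaged potential has a ridge along a level set of $k\cdot(\theta,t)$. Loops that cross the ridge have action bounded away from zero, so in a finite cover the Aubry set has several static classes. In Sections 3 and 4 we find a connected set of such cohomology classes that meets every $U_i$.

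Some of the static classes are joined by minimizing heteroclinic orbits. If there are only finitely many of these, an orbit can change its cohomology class slightly while it follows one of them. This is shown in Section 5.

In Section 6 we obtain the finiteness by adding random bumps at all scales. The small bumps force every semi-static orbit to come $\delta$-close to one of three points within a time polynomial in $1/\delta$. Up to an error $\delta$, the heteroclinic orbits of all classes therefore solve only polynomially many variational problems, and a union bound finishes the proof.

## 2. Sufficient condition for Arnold diffusion

### 2.1. Split and tame cohomology classes

Fix an open ball $B'$ with $\mathcal P\subset B'$ and $\overline{B'}\subset B^2$. Fix a smooth function $\zeta(p)$ equal to $1$ on $B'$ and compactly supported in $B^2$. Choose $K$ so that $\|\zeta H_1\|_{C^2}<K$ for all $H_1\in\mathcal S^r$. We write $\Theta=(\theta,t)\in\mathbb T^3$, and $\|\cdot\|_0$ for the supremum norm on $\mathbb T^3\times B'$.

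A Hamiltonian $H=H_0+\epsilon H_1$ on $\mathbb T^3\times\mathbb R^2$ is *admissible* if $\|H_1\|_{C^2}<K$ and $0<\epsilon<\epsilon_*$. Here $\epsilon_*\le1$ is so small that $(2D)^{-1}\mathrm{Id}\le\partial_p^2H\le2D\,\mathrm{Id}$. Such an $H$ is Tonelli. Let $L$ and $L_0$ be the Lagrangians of $H$ and $H_0$.

A *curve* is an absolutely continuous map $t\mapsto(\theta(t),t)$ with values in $\mathbb T^3$ or in the eightfold cover
$$M=\mathbb R^3/2\mathbb Z^3.$$
A *loop* is a curve whose endpoints coincide. For a cohomology class $c\in\mathbb R^2$, the action is
$$\mathbb A_c(\gamma)=\int_\gamma\big(L(\theta,\dot\theta,t)-c\cdot\dot\theta+\alpha(c)\big)\,dt,$$
where $\alpha(c)$ is the least constant for which **all loops have non-negative action**. It is the same for $\mathbb T^3$ and $M$, since a loop in $\mathbb T^3$ traversed twice lifts to a loop in $M$.

The following objects are all taken in $M$.

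- A *minimizer* minimizes the action among curves with the same endpoints and duration. It is the projection of an orbit $(\theta,p)(t)$.
- The *Peierls barrier* $h_c(z,z')$ is the lower limit of the minimal action from $z$ to $z'$, as the duration tends to infinity.
- The *Aubry set* is $\mathcal A(c)=\{z:h_c(z,z)=0\}$. The relation $h_c(z,z')+h_c(z',z)=0$ divides it into compact *static classes*.
- A curve defined on $\mathbb R$ is *semi-static* if each of its segments minimizes the action among curves with the same endpoints and any duration. The *Mañé set* $\mathcal N(c)$ is the union of these curves.

**Definition 2.1.** The class $c$ is *split* if it has at least two static classes. It is *tame* if it has finitely many static classes and $\mathcal N(c)\setminus\mathcal A(c)$ is a finite union of semi-static curves.

**Lemma 2.2.** *There is $C_0=C_0(D,K)$ such that every minimizer of $\mathbb A_c$ of duration at least $\epsilon^{-1/2}$ satisfies*
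$$|p-c|\le C_0\sqrt\epsilon,\qquad|\dot\theta-\nabla H_0(c)|\le C_0\sqrt\epsilon.$$

*Proof.* We have $|L-L_0|\le K\epsilon$, and $L_0(v)-c\cdot v+H_0(c)$ is comparable to $|v-\nabla H_0(c)|^2$. On a subinterval of length $T=\epsilon^{-1/2}$, compare the minimizer with a straight line that has the same endpoints and velocity $\nabla H_0(c)+O(1/T)$. This gives $\int|\dot\theta-\nabla H_0(c)|^2dt=O(\epsilon T)$, so the integrand is $O(\epsilon)$ at some time. Since $\dot\theta=\nabla H_0(p)+O(\epsilon)$ and $\dot p=O(\epsilon)$, both estimates hold on the whole subinterval. ∎

### 2.2. Proof of the main theorem

Theorem 1.1 follows from three statements.

**Theorem 2.3** (see Section 4). *Given $\mathcal P$, there are a dense set $\mathcal F\subset\mathcal S^r$ and numbers $\eta(F)>0$, $F\in\mathcal F$, with the following property. For any open sets $U_1,\dots,U_N$ meeting $\mathcal P$ there is $\epsilon_1(F)\in(0,\epsilon_*)$ such that every admissible Hamiltonian with $\|H_1-F\|_0<\eta(F)$ and $\epsilon<\epsilon_1(F)$ has a connected set $\mathcal C$ of split classes satisfying:*

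1. *the closed $C_0\sqrt\epsilon$-neighborhood of $\mathcal C$ lies in $B'$;*
2. *each $U_i$ contains the closed ball of radius $C_0\sqrt\epsilon$ about some $c_i\in\mathcal C$.*

**Theorem 2.4** (see Section 5). *Let $H$ be admissible, let $\mathcal C\subset B^2$ be a connected set of classes that are split and tame, and let $c_1,\dots,c_N\in\mathcal C$. There are times $0<T_1<\dots<T_N$ and an orbit with $|p(T_i)-c_i|\le C_0\sqrt\epsilon$ for all $i$ and $\operatorname{dist}(p(t),\mathcal C)\le C_0\sqrt\epsilon$ on $[0,T_N]$.*

**Theorem 2.5** (see Section 6). *Let $H$ be admissible. There are potentials $V\in C^r(\mathbb T^3)$ of arbitrarily small norm such that every $c\in B^2$ is tame for $H-V$.*

*Proof of Theorem 1.1.* For $F\in\mathcal F$ let $\mathcal U_F=\{H_1\in\mathcal S^r:\|H_1-F\|_0<\eta(F)\}$. Put
$$\mathcal U=\bigcup_F\mathcal U_F,\qquad\epsilon_0=\sup_F\ \epsilon_1(F)\,\mathbf 1_{\mathcal U_F}.$$
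The set $\mathcal U$ is open, dense and independent of the $U_i$. The function $\epsilon_0$ is lower semi-continuous and positive on $\mathcal U$, so $\mathcal V$ is open. Let $\mathcal W$ be the set of perturbations in $\mathcal V$ that have the required orbit. It is open, by continuous dependence of solutions.

To prove density, let $\epsilon H_1\in\mathcal V$, and choose $F$ with $H_1\in\mathcal U_F$ and $\epsilon<\epsilon_1(F)$. Apply Theorem 2.5 to $H_0+\epsilon\zeta H_1$. If $V$ is small enough, $H_0+\epsilon(\zeta H_1-V/\epsilon)$ satisfies the hypotheses of Theorem 2.3. Theorem 2.4 then gives an orbit that visits the $U_i$ in order and stays over $B'$. It is also an orbit of $H_0+\epsilon H_1-V$, so $\epsilon H_1-V\in\mathcal W$. ∎

## 3. Averaging the action

We shall show that classes are split by ruling out the loops of the next lemma.

**Lemma 3.1.** *Suppose $c$ is not split, and let $k\in\mathbb Z^3$ be primitive. Then $\mathbb T^3$ contains loops of arbitrarily small action on which $|\dot\theta-\nabla H_0(c)|\le C_0\sqrt\epsilon$ and $k\cdot\Theta$ takes every value in $\mathbb T$.*

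*Proof.* Take $z\in\mathcal A(c)$ and $e\in\mathbb Z^3$ with $k\cdot e=1$. By symmetry $z+e\in\mathcal A(c)$, so $h_c(z,z+e)+h_c(z+e,z)=0$. Concatenate two long minimizers that nearly realize these barriers. Along the first, $k\cdot\Theta$ changes by an odd integer. Project to $\mathbb T^3$ and use Lemma 2.2. ∎

### 3.1. The slow system

A *model* is a function
$$F(\Theta,p)=F_0(p)+\sum_{m\in\mathcal L}F_m(m\cdot\Theta,p),$$
where $\mathcal L$ is a finite set of pairwise non-parallel primitive vectors of $\mathbb Z^3$, all terms are $C^r$, and each $F_m$ is $1$-periodic in its first argument. Put $\Omega_m(p)=m\cdot(\nabla H_0(p),1)$.

A *scaling sequence* for $F$ consists of admissible Hamiltonians $H_0+\epsilon_jH_1^j$ and classes $c_j=p_j+\sqrt{\epsilon_j}\,\bar c_j$ with
$$\epsilon_j\to0,\qquad\|H_1^j-F\|_0\to0,\qquad p_j\to p_*\in B',\qquad\bar c_j\to\bar c,$$
together with a set $\mathcal R\subset\mathcal L$ such that:

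- for $m\in\mathcal R$, we have $\Omega_m(p_j)=0$ for all $j$;
- for $m\in\mathcal L\setminus\mathcal R$, either $|\Omega_m(p_j)|/\sqrt{\epsilon_j}\to\infty$ or $F_m(\cdot,p_*)\equiv0$.

Fix such a sequence. Let $\omega_j=\nabla H_0(p_j)$ and $A=\partial^2H_0(p_*)$. We write $\langle a,b\rangle=a\cdot Ab$, $|a|_A^2=\langle a,a\rangle$ and $|v|^2_{A^{-1}}=v\cdot A^{-1}v$. The *averaged potential* on $\mathbb T^2$ is
$$U(x)=-\sum_{m\in\mathcal R}F_m(\hat m\cdot x,p_*).$$
We describe curves by the position $x=\theta-t\omega_j$ and the *slow time* $s=\sqrt{\epsilon_j}\,t$, and we write $x'=dx/ds$.

**Lemma 3.2.** *For every $R$ there are constants $E_j$ and $\eta_j\to0$ such that every curve with $|x'|\le R$ and slow duration $S$ satisfies*
$$\Big|\epsilon_j^{-1/2}\mathbb A_{c_j}(\gamma)-\int\big(\tfrac12|x'|^2_{A^{-1}}-\bar c\cdot x'+U(x)\big)\,ds-E_jS\Big|\le\eta_j(1+S).$$

*Proof.* The Legendre transform gives $L=L_0(v)-\epsilon_jH_1^j(\Theta,\nabla L_0(v))+O(\epsilon_j^2)$. Substitute $v=\omega_j+\sqrt{\epsilon_j}\,x'$ and expand $L_0$ at $\omega_j$. Uniformly for $|x'|\le R$,
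$$L-c_j\cdot v+\alpha(c_j)=\epsilon_j\big(\tfrac12|x'|^2_{A^{-1}}-\bar c\cdot x'-F(\Theta,p_*)+\mathrm{const}_j+o(1)\big).$$
For $m\in\mathcal R$ we have $m\cdot\Theta=\hat m\cdot x$, and these terms give $U$. For any other non-zero term, write $F_m(\cdot,p_*)=\mathrm{const}+Y'$ with $Y$ periodic. Along the curve,
$$Y'(m\cdot\Theta)=\frac{\sqrt{\epsilon_j}}{\Omega_m(p_j)}\Big(\frac d{ds}Y(m\cdot\Theta)-Y'(m\cdot\Theta)\,\hat m\cdot x'\Big).$$
The integral of this in $s$ is $o(1)(1+S)$. ∎

### 3.2. Ridges

Let $\mathbb G=\{y\in\mathbb T^2:\hat m\cdot y=0\text{ in }\mathbb T\text{ for all }m\in\mathcal R\}$. This closed subgroup contains every $\omega_j$, and $U$ is invariant under it. Given a $\mathbb G$-invariant function $w\in C^1(\mathbb T^2)$ and a constant $E$, put
$$I=\bar c+\nabla w,\qquad X=AI,\qquad G=U+E-\tfrac12|I|_A^2,\qquad\Lambda=\tfrac12|x'-X(x)|^2_{A^{-1}}+G(x).$$
Expanding the square gives
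$$\tfrac12|x'|^2_{A^{-1}}-\bar c\cdot x'+U=\Lambda+\nabla w\cdot x'-E.\tag{3.1}$$

**Definition 3.3.** The scaling sequence has a *ridge* along $k\in\mathcal R$ if one can choose $w$, $E$ and a non-empty compact $\mathbb G$-invariant set $Z\subset\mathbb T^2$ with finitely many components so that:

- **[R1]** $G\ge0$ everywhere, and $G>0$ on some level set of $\hat k\cdot x$.
- **[R2]** Every solution of $x'=X(x)$ that stays in $\{G=0\}$ for $s\ge0$ has a limit point in $Z$.
- **[R3]** For every $S\ge1$, any two points of one component of $Z$ are joined in slow time $S$ by a path with $|x'|=O(1)$ and $\int\Lambda\,ds=O(1/S)$, uniformly in the points.

**Proposition 3.4.** *If a scaling sequence has a ridge, then $c_j$ is split for all large $j$.*

The idea is that a loop of small action must win back what it pays on the ridge. It can do so only slowly and near $Z$, and a part of it can then be closed into a loop of negative action.

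*Proof.* The function $w(\theta-t\omega_j)$ is well defined on $\mathbb T^3$. Let $J_j(\gamma)$ be $\epsilon_j^{-1/2}\mathbb A_{c_j}(\gamma)$ minus the increment of this function along $\gamma$. Then $J_j\ge0$ on loops.

Suppose the claim fails along a subsequence. Lemma 3.1 gives loops $\gamma_j$ with $J_j(\gamma_j)\to0$ and $|x'|$ bounded, on which $\hat k\cdot x$ takes all values. Their slow durations $S_j$ are therefore bounded below. Fix $R\ge1$ bounding their speeds and those in [R3]. By Lemma 3.2 and (3.1), after shifting $E_j$,
$$\Big|J_j(\gamma)-\int_\gamma\Lambda\,ds-E_jS\Big|\le\eta_j(1+S).\tag{3.2}$$

*Step 1: $E_j\to0$.* Applying (3.2) to $\gamma_j$ and using $\Lambda\ge0$ gives $\limsup E_j\le0$.

Let $q$ be the number of components of $\mathbb G$. For $n\in q\mathbb Z$, the point $n\omega_j$ lies in the identity component of $\mathbb G$, so translation by it preserves each component of $Z$. Given $S\ge1$, choose $n\in q\mathbb Z$ with $n\sqrt{\epsilon_j}\in[S,S+1]$. By [R3], join a point $z\in Z$ to $z-n\omega_j$ in slow time $n\sqrt{\epsilon_j}$. This path is a loop in $\mathbb T^3$, so (3.2) gives $\liminf E_j\ge-O(S^{-2})$. Hence $E_j\to0$, and we absorb it into $\eta_j$.

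*Step 2: closing.* For every $\kappa>0$ there is $\rho>0$ with the following property for large $j$. If $\theta$ and $\theta^*$ are within $\rho$ of the same component of $Z$, then some curve from $(\theta,0)$ to $(\theta^*,0)$ has $J_j\le\kappa$.

Indeed, take $n$ as in Step 1, with $S$ large and fixed. The point $\theta^*-n\omega_j$ is within $\rho$ of the same component. Join $\theta$ to it by two straight pieces of slow duration $\rho$, with a path from [R3] between them. By (3.2), the result has $J_j\le O(\rho)+O(1/S)+o(1)$.

*Step 3: the descent.* Start $\gamma_j$ on the level set in [R1], and let $g_j(s)$ be the value of $J_j$ on its initial piece of slow duration $s$. By [R1] and the bound on the speed, there is $\Delta>0$ such that $\max g_j>\Delta$ for large $j$. On the other hand, $g_j(S_j)\to0$.

For $b\in(0,\Delta)$, let $s_j(b)$ be the last time at which $g_j=b$. For $s\ge s_j(b)$, (3.2) gives
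$$b\ \ge\ g_j(s)\ \ge\ b+\int_{s_j(b)}^s\Lambda\,ds-\eta_j\big(1+s-s_j(b)\big).$$
Hence $S_j-s_j(b)\to\infty$. Moreover, on any interval of fixed length starting at $s_j(b)$, we have $g_j\to b$ and $\int\Lambda\,ds\to0$. So a subsequence of the paths $x(s_j(b)+\cdot)$ converges locally uniformly to a solution of $x'=X(x)$ in $\{G=0\}$.

By [R2], there are integer times $t_j(b)$, later than the slow time $s_j(b)$, at which $g_j=b+o(1)$ and $x$ is within $\rho$ of $Z$. At these times $\theta=x+t\omega_j$ is also within $\rho$ of $Z$.

*Step 4: a negative loop.* Suppose $Z$ has $\ell$ components. Put $\kappa=\Delta/(2\ell+4)$, take $\rho$ from Step 2, and apply Step 3 to the levels $b=2\kappa,4\kappa,\dots,2(\ell+1)\kappa$. For two levels $b>b^*$, the points $\theta(t_j(b))$ and $\theta(t_j(b^*))$ are within $\rho$ of the same component. We have $t_j(b)<t_j(b^*)$, since $g_j\le b^*$ after $s_j(b^*)$. The piece of $\gamma_j$ between these times has $J_j\le-2\kappa+o(1)$. Step 2 closes it into a loop with $J_j<0$, a contradiction. ∎

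## 4. Choice of cohomology classes

We say that $H_0+\epsilon H_1$ is *$\eta$-close* to a model $F$ if it is admissible, $\epsilon<\eta$ and $\|H_1-F\|_0<\eta$.

### 4.1. Single resonances

**Lemma 4.1.** *Let $F$ be a model, $k\in\mathcal L$, and $\Gamma\subset S_k\cap B'$ a compact segment. Suppose that, for each $p\in\Gamma$, the function $F_k(\cdot,p)$ is not constant and its set of maxima has finitely many components. Let $Y$ be a finite set containing every $p\in\Gamma$ at which some other $m\in\mathcal L$ has $\Omega_m(p)=0$ and $F_m(\cdot,p)\not\equiv0$.*

*Then there is $\eta>0$ such that, for every Hamiltonian $\eta$-close to $F$, all classes in the tube*
$$\big\{c:\ |c-p|\le\eta\sqrt\epsilon\ \text{ for some }p\in\Gamma\text{ with }\operatorname{dist}(p,Y)\ge\sqrt\epsilon/\eta\big\}$$
*are split.*

*Proof.* Otherwise, letting $\eta\to0$, we find non-split classes $c_j=p_j+o(\sqrt{\epsilon_j})$ with $p_j\in\Gamma$, $p_j\to p_*$ and $\operatorname{dist}(p_j,Y)/\sqrt{\epsilon_j}\to\infty$. If $m\ne k$ and $\Omega_m(p_*)=0$, then $S_m$ is transverse to $S_k$, so $|\Omega_m(p_j)|\ge\mathrm{const}\cdot|p_j-p_*|$. Thus we have a scaling sequence with $\mathcal R=\{k\}$ and $\bar c=0$.

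Take $w=0$, $G=U-\min U$ and $Z=\{G=0\}$. Then $X=0$, and [R1] and [R2] hold. The components of $Z$ are straight circles or annuli, and uniform motion along a straight segment gives [R3]. This contradicts Proposition 3.4. ∎

### 4.2. Double resonances

Let $k,l\in\mathcal L$ be distinct and let $p_*\in S_k\cap S_l\cap B'$. Put
$$U_m=\max F_m(\cdot,p_*)-F_m(\cdot,p_*)\quad(m=k,l),\qquad\lambda=\langle\hat k,\hat l\rangle/|\hat l|_A^2,$$
where $A=\partial^2H_0(p_*)$. We assume:

- **[D1]** Every other $m\in\mathcal L$ has $\Omega_m(p_*)\ne0$ or $F_m(\cdot,p_*)\equiv0$.
- **[D2]** The zero set of $U_k$ is an arc whose length lies in $(\frac12,1)$.
- **[D3]** The zero set of $U_l$ has finitely many components, and $|\lambda|\cdot\operatorname{Leb}\{U_l>0\}\le\frac12$.

**Lemma 4.2.** *There is a continuous curve $\bar c:\mathbb R\to\mathbb R^2$ with $\bar c(0)=0$ such that:*

1. *$\langle\hat l,\bar c(\sigma)\rangle\to\pm\infty$ and $\langle\hat k,\bar c(\sigma)\rangle\to0$ as $\sigma\to\pm\infty$;*
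2. *for every $\sigma_0$ there is $\eta>0$ such that the classes $p_*+\sqrt\epsilon\,\bar c(\sigma)$, $|\sigma|\le\sigma_0$, are split for every Hamiltonian $\eta$-close to $F$.*

*Proof.* The angles $\varphi=\hat l\cdot x$ and $\psi=\hat k\cdot x$ define a finite covering $\mathbb T^2\to\mathbb T^2$. For $\mathcal R=\{k,l\}$, the averaged potential is $U_l(\varphi)+U_k(\psi)$ up to a constant. We use those motions of the pendulum $U_l$ along which $\psi$ has no mean drift. Put
$$f_\sigma(\varphi)=\begin{cases}\sigma\,|\hat l|_A\sqrt{2U_l(\varphi)},&|\sigma|\le1,\\[2pt]\operatorname{sgn}(\sigma)\,|\hat l|_A\sqrt{2(U_l(\varphi)+|\sigma|-1)},&|\sigma|>1.\end{cases}$$
Let $\nu_\sigma=\big(\int_0^1d\varphi/f_\sigma\big)^{-1}$ for $|\sigma|>1$, and $\nu_\sigma=0$ otherwise. Since $U_l$ is $C^2$ and has minimum $0$, the function $\sqrt{U_l}$ is Lipschitz and $\int U_l^{-1/2}=\infty$. Hence $\nu_\sigma$ is continuous.

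With $k^\perp=\hat k-\lambda\hat l$, define
$$I=f_\sigma(\varphi)\,\frac{\hat l}{|\hat l|_A^2}-\lambda\nu_\sigma\,\frac{k^\perp}{|k^\perp|_A^2}.$$
Let $\bar c(\sigma)$ be the mean of $I$. Then $I=\bar c(\sigma)+\nabla w$, where $w$ is a $C^1$ function of $\varphi$. For a suitable $E$,
$$G=U_k(\psi)+\max(0,1-\sigma^2)\,U_l(\varphi),$$
and the equation $x'=X(x)$ reads
$$\varphi'=f_\sigma(\varphi),\qquad\psi'=\lambda\big(f_\sigma(\varphi)-\nu_\sigma\big).$$

We have $\langle\hat l,\bar c\rangle=\int f_\sigma$ and $\langle\hat k,\bar c\rangle=\lambda(\int f_\sigma-\nu_\sigma)$. The oscillation of $f_\sigma$ tends to $0$ as $|\sigma|\to\infty$, which proves (1).

If (2) failed, there would be a scaling sequence of non-split classes with $p_j=p_*$, $\mathcal R=\{k,l\}$ and limit $\bar c(\sigma)$. By Proposition 3.4, it is enough to find a ridge along $k$ for each $\sigma$. Condition [R1] follows from [D2].

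*Case $|\sigma|\le1$.* Let $Z=\{U_k=U_l=0\}$. If $|\sigma|<1$, then $Z=\{G=0\}$. If $|\sigma|=1$, then along every solution $\varphi$ tends to a zero of $U_l$. In both cases [R2] holds. The field $X$ vanishes on $Z$, and two points of a component are joined inside it by a straight segment of bounded length. This gives [R3].

*Case $|\sigma|>1$.* The function $\Psi(\varphi)=\lambda\int_0^\varphi(1-\nu_\sigma/f_\sigma)$ is periodic, and $y=\psi-\Psi(\varphi)$ is a first integral of $X$. The integrand is less than $1$. It is non-positive where $U_l=0$, because $|f_\sigma|$ is smallest there. So, by [D3], the oscillation of $\Psi$ is at most $\frac12$.

By [D2], the values of $y$ for which $y+\Psi(\mathbb T)\subset\{U_k=0\}$ form a non-empty closed arc. Let $Z$ be the set where $y$ lies in this arc. Since $\varphi$ runs around the circle, a solution stays in $\{G=0\}$ exactly when it lies in $Z$. This gives [R2].

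The angles $\nu_\sigma\int_0^\varphi d\varphi/f_\sigma$ and $y$ define another finite covering of $\mathbb T^2$. In these coordinates $X$ is constant, and the components of $Z$ are straight annuli parallel to it. Adding to $X$ a constant drift of size $O(1/S)$ joins any two points of such an annulus, inside it, in time $S$. This gives [R3]. ∎

### 4.3. Connecting single and double resonances

*Proof of Theorem 2.3.* Enlarging $\mathcal P$ inside $B'$, we may assume that none of its segments is a point. We represent each resonance by a primitive vector of $\mathbb Z^3$.

*Step 1: a trigonometric polynomial.* Approximate a given element of $\mathcal S^r$ by a Fejér mean in $\Theta$. For each segment $\Gamma\subset S_k$ of $\mathcal P$, the $k$-th Fourier coefficient maps $\Gamma$ onto a null subset of $\mathbb C$. By adding a small term $\operatorname{Re}(ae^{2\pi ik\cdot\Theta})$, we make this coefficient nowhere zero on $\Gamma$. Normalize, and group the harmonics by direction. We obtain a model $P\in\mathcal S^r$, with set of vectors $\mathcal L_0$.

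Let $Y$ be the finite set of points lying on two of the curves $S_l$, $l\in\mathcal L_0$. Call the components of the sets $\Gamma\setminus Y$ *edges*. Lemma 4.1 applies to $P$, $Y$ and every segment of $\mathcal P$, with a common constant $\eta_1$.

*Step 2: a route through the edges.* Use the frequency $\nabla H_0(p)$ as a coordinate, so that resonant curves become rational lines. The domain $B'\setminus Y$ contains a simple polygonal arc that crosses every edge: choose disjoint short transversals to the edges and join them one after another. Move the vertices slightly so that they are rational and lie on no $S_l$ with $l\in\mathcal L_0$. The arc then crosses these lines at finitely many rational points.

Consider a crossing with $S_l$, at frequency $\omega$. The lattice $\{m\in\mathbb Z^3:m\cdot(\omega,1)=0\}$ has rank two. Complete $l$ to a basis $(l,k)$ of it. Then $k$ is primitive, and by adding a multiple of $l$ to $k$ we arrange that $|\lambda|\le\frac12$. Unless the arc already follows $S_k$ there, replace it in a small disc by three segments with rational vertices, the middle one crossing $S_l$ at $\omega$ along $S_k$.

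The result is a simple arc, the *route*, which still crosses every edge. It consists of segments $\Gamma_i\subset S_{k_i}$, and consecutive segments lie on different lines. No $k_i$ is parallel to a vector of $\mathcal L_0$, and we choose signs so that parallel $k_i$ are equal. Call *nodes* the corners of the route and its crossings with the lines $S_l$, $l\in\mathcal L_0$.

*Step 3: the model.* Choose a smooth $\beta:\mathbb T\to[0,1]$ such that $\{\beta>0\}$ is an arc of length $\kappa\in(0,\frac12)$. Take $\kappa$ so small that $\kappa|\lambda|\le\frac12$ at each corner, for both orderings of its two vectors. Choose smooth functions $\zeta_i(p)$ equal to $1$ on $\Gamma_i$ and to $0$ on the segments of the route disjoint from $\Gamma_i$. Put
$$F=\mu\Big(P-\delta\sum_i\zeta_i(p)\,\beta(k_i\cdot\Theta)\Big),$$
where $\mu>0$ makes $\|F\|_{C^r}=1$. As $\delta\to0^+$ we have $F\to P$ in $C^r$. Hence the functions $F$ obtained in this way, with $\delta>0$ and $\|F-P\|_0<\eta_1/2$, form a dense set $\mathcal F\subset\mathcal S^r$.

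On $\Gamma_i$ we have $F_{k_i}=-\mu\delta\beta$. Another term of $F$ can be both resonant and non-zero on $\Gamma_i$ only at a node, where it belongs to the second line through that node. So Lemma 4.1 applies to $F$ and to each $\Gamma_i$, with the nodes as the finite set and a common constant $\eta_2$.

Conditions [D1]–[D3] hold with $k=k_i$ at every node of $\Gamma_i$. At a corner, [D3] follows from the choice of $\kappa$. At a crossing, it holds because $|\lambda|\le\frac12$ and $U_l$ is a trigonometric polynomial.

*Step 4: a connected set.* Let $p_*$ be a node of $\Gamma_i$ and let $\bar c$ be the curve of Lemma 4.2. The tangent line to $S_{k_i}$ at $p_*$ is $\{\langle\hat k_i,\cdot\rangle=0\}$. Choose $\sigma_0$ so that $\bar c(\sigma_0)$ and $\bar c(-\sigma_0)$ are within $\eta_2/2$ of two points of this line that have norm greater than $2/\eta_2$ and lie on opposite sides of $0$.

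The arc $p_*+\sqrt\epsilon\,\bar c([-\sigma_0,\sigma_0])$ contains $p_*$. For small $\epsilon$, it meets the tube around $\Gamma_i$ on each side of $p_*$ to which $\Gamma_i$ extends. So the union of all these arcs and of the tubes around the $\Gamma_i$ is connected and contains all nodes. Let $\eta(F)$ be the minimum of $\eta_1/2$, $\eta_2$ and the constants that Lemma 4.2 gives for these arcs. So far nothing depends on the sets $U_i$.

Finally, pick $c_i\in U_i$ on an edge, and join it along that edge to a node. These compact arcs are disjoint from $Y$, so by Step 1 they consist of split classes when $\|H_1-F\|_0<\eta(F)$ and $\epsilon$ is small. Adding them to the union above gives $\mathcal C$. Properties (1) and (2) hold once $\epsilon_1(F)$ is small enough. ∎

## 5. Weak KAM theory and the diffusion mechanism

### 5.1. Standard facts

Let $\Sigma=\{t=0\}\subset M$. For $x,y\in\Sigma$, let $h_c^n(x,y)$ be the minimal action from $x$ to $y$ in time $2n$. Thus $h_c=\liminf h_c^n$ on $\Sigma\times\Sigma$. We omit $c$ when it is fixed. The following facts hold for all time-periodic Tonelli Hamiltonians; see [Ma1], [Be1], [Be2, Sections 1–4] and [CIS].

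- **[K1]** For bounded $c$ and $n\ge1$, the functions $h_c^n$ are equi-Lipschitz, and each depends continuously on $c$. If $(\theta,p)(t)$ realizes $h_c^n(x,y)$, then $c-p(0)$ and $p(2n)-c$ are super-differentials of $h_c^n$ in $x$ and in $y$, respectively.
- **[K2]** The barrier $h$ is continuous on $M\times M$ and satisfies the triangle inequality. The set $\mathcal A$ is non-empty, and $h(z,z')=\min_{a\in\mathcal A}\big(h(z,a)+h(a,z')\big)$. If $z$ or $z'$ is in $\mathcal A$, every curve from $z$ to $z'$ has action at least $h(z,z')$.
- **[K3]** If $h(z_1,z)+h(z,z_2)=h(z_1,z_2)$, then $z$ lies on a semi-static curve all of whose points satisfy this equality. In particular $\mathcal A\subset\mathcal N$.
- **[K4]** The limit points of a semi-static curve as $t\to\pm\infty$ lie in $\mathcal A$. A semi-static curve that meets $\mathcal A$ is contained in one static class.

### 5.2. A variational problem with interior minima

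Let $c$ be split and tame. Then $(\mathcal N\setminus\mathcal A)\cap\Sigma$ is countable. Let $\mathcal A_1,\dots,\mathcal A_m$ be the static classes, with $m\ge2$, and pick $z_i\in\mathcal A_i\cap\Sigma$. By [K2],
$$h(x,y)=\min_i\big(h(x,z_i)+h(z_i,y)\big).\tag{5.1}$$

For $b\in\mathbb R^m$, put $v_b=\min_i\big(b_i+h(z_i,\cdot)\big)$. Say that $i$ *precedes* $j$ if $i\ne j$ and $b_i+h(z_i,z_j)\le b_j$. This relation has no cycles, by the triangle inequality and because $h(z_i,z_j)+h(z_j,z_i)>0$ for $i\neq j$. So passing repeatedly to a predecessor always ends at a *source*, that is, an index without predecessors. Being a source is an open condition on $b$.

**Lemma 5.1.** *If $j$ is a source for $b$, there is an open set $O\subset\Sigma$ such that:*

1. *on $\overline O$, the minimum defining $v_b$ is attained only at $i=j$;*
2. *for every $y\in\Sigma$, the minimum of $v_b+h(\cdot,y)$ on $\overline O$ equals $b_j+h(z_j,y)$ and is not attained on $\partial O$.*

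*Proof.* For $x\in\mathcal A_j$ and $i\ne j$,
$$b_i+h(z_i,x)\ge b_i+h(z_i,z_j)-h(x,z_j)>b_j+h(z_j,x).$$
So (1) holds for the $\rho$-neighborhood $O$ of $\mathcal A_j\cap\Sigma$ when $\rho$ is small. For all but countably many small $\rho$, its boundary misses $\mathcal N$. On $\overline O$ we minimize $b_j+h(z_j,x)+h(x,y)$. The minimum is $b_j+h(z_j,y)$, and by [K3] it is attained only on $\mathcal N$. ∎

**Lemma 5.2.** *For every $u\in C(\Sigma)$ there are open sets $O_1,O_2,O_3\subset\Sigma$, with $O_2$ a small disc, with the following property. For every $y\in\Sigma$, all minimum points of*
$$u(x_0)+h(x_0,x_1)+h(x_1,x_2)+h(x_2,x_3)+h(x_3,y)\tag{5.2}$$
*on $\Sigma\times\overline O_1\times\overline O_2\times\overline O_3$ lie in $\Sigma\times O_1\times O_2\times O_3$.*

*Proof.* By (5.1), minimizing the first two terms over $x_0$ gives $v_b(x_1)$, where $b_i=\min(u+h(\cdot,z_i))$. Renumber the classes so that $1$ is a source for $b$, and take $O_1$ from Lemma 5.1. For any $x_2$, the minimum of the first three terms is then $b_1+h(z_1,x_2)$, and it requires $x_1\in O_1$.

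Next we find a point $z\in\Sigma\setminus\mathcal A$ with $h(z_1,z)+h(z,z_2)=h(z_1,z_2)$. Take curves from $z_1$ to $z_2$ whose actions tend to $h(z_1,z_2)$, and a Hausdorff limit of their images. By [K2], all points of this limit satisfy the equality. The limit is connected and meets two of the finitely many static classes, so it is not contained in $\mathcal A$. Now [K3] and [K4] provide $z$.

Put $b_i'(x)=h(z_1,x)+h(x,z_i)$. Then $b_i'(z)\ge h(z_1,z_i)$, with equality for $i=2$. If equality holds for $j$, and $i$ precedes $j$ for the vector $b'(z)$, then
$$b_i'(z)+h(z_i,z_j)\le h(z_1,z_j)\le h(z_1,z_i)+h(z_i,z_j),$$
so equality holds for $i$. Hence it holds for some source $j$ of $b'(z)$.

Let $O_2$ be a disc about $z$ whose boundary misses $\mathcal N$. Take it so small that $j$ is still a source for the vector $b''$ given by $b_i''=\min_{\overline O_2}b_i'$. The minimum of $b_j'$ on $\overline O_2$ is $h(z_1,z_j)$. By [K3] it is attained only on $\mathcal N$, hence only in $O_2$.

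By (5.1), the minimum of the first four terms of (5.2) is $b_1+v_{b''}(x_3)$. Take $O_3$ from Lemma 5.1, applied to $b''$ and $j$. Part (2) of that lemma shows that $x_3\in O_3$ at every minimum point. Part (1) and (5.1) show that $x_2$ then minimizes $b_j'$, so $x_2\in O_2$. ∎

### 5.3. Construction of the orbit

*Proof of Theorem 2.4.* We work in the cover. Let $c\in\mathcal C$, $u\in C(\Sigma)$ and $0\le i\le N$. Call the pair $(c,u)$ *$i$-reachable* if for every $y\in\Sigma$ there is an orbit on some interval $[0,2n]$, $n\ge0$, such that:

- $p(t)$ stays within $C_0\sqrt\epsilon$ of $\mathcal C$;
- $p(t)$ comes within $C_0\sqrt\epsilon$ of $c_1,\dots,c_i$ at increasing positive times;
- $\theta(2n)=y$, and $p(2n)-c$ is a super-differential of $u$ at $y$.

Let $\mathcal C_i$ be the set of classes that occur in $i$-reachable pairs. Taking $u=0$ and $n=0$ shows that $\mathcal C_0=\mathcal C$. It suffices to prove by induction that $\mathcal C_i=\mathcal C$ for all $i$.

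We use the following observation. If a sum of functions has a local minimum at a point where each has a super-differential, then these super-differentials add up to zero.

Let $(c,u)$ be $i$-reachable, let $2n\ge\epsilon^{-1/2}$, and put $\tilde u(y)=\min_x\big(u(x)+h_c^n(x,y)\big)$. By the observation and [K1], a minimizer from an optimal $x$ to $y$ continues the orbit that arrives at $x$. Its final momentum minus $c$ is a super-differential of $\tilde u$ at $y$. By Lemma 2.2, the pair $(c,\tilde u)$ is $i$-reachable, and it is $(i+1)$-reachable if $c=c_{i+1}$. Note that the functions $\tilde u$ are equi-Lipschitz.

Now assume $\mathcal C_{i-1}=\mathcal C$. Then $c_i\in\mathcal C_i$. If $\mathcal C_i\ne\mathcal C$, connectedness gives $c\in\mathcal C$ and sequences $c_j'\in\mathcal C_i$ and $c_j''\in\mathcal C\setminus\mathcal C_i$, both tending to $c$. Choose $i$-reachable pairs $(c_j',u_j)$ with the $u_j$ equi-Lipschitz. After adding constants and passing to a subsequence, $u_j\to u$ uniformly.

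Apply Lemma 5.2 to $c$ and $u$. By compactness, its conclusion also holds for every continuous function of $(x_0,\dots,x_3,y)$ that is uniformly close enough to (5.2).

By equicontinuity, we can choose $n_1\le n_2$, with $2n_1\ge\epsilon^{-1/2}$, so that $\min_{n_1\le n\le n_2}h_c^n$ is uniformly as close to $h_c$ as we wish. Let $h'$ and $h''$ be the corresponding minima for $c_j'$ and $c_j''$. Let $z$ be the center of $O_2$, and consider
$$u_j(x_0)+h'(x_0,x_1)+h'(x_1,x_2)+(c_j'-c_j'')\cdot(x_2-z)+h''(x_2,x_3)+h''(x_3,y).$$
The linear term is well defined because $O_2$ is a small disc. For large $j$ this function is close to (5.2). So its minimum $v(y)$ over $\Sigma\times\overline O_1\times\overline O_2\times\overline O_3$ is attained at an interior point.

At such a point, take the orbit arriving at $x_0$ and the four minimizers that realize the terms $h'$ and $h''$. By the observation, their momenta match at $x_0$, $x_1$ and $x_3$. At $x_2$, the incoming and outgoing momenta satisfy
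$$(p^--c_j')+(c_j'-c_j'')+(c_j''-p^+)=0,$$
so they match there too. The pieces therefore form one orbit, and its final momentum minus $c_j''$ is a super-differential of $v$ at $y$. By Lemma 2.2, the pair $(c_j'',v)$ is $i$-reachable. This contradicts $c_j''\notin\mathcal C_i$. ∎

## 6. Generic properties of Mañé sets

### 6.1. Random potentials

For each $n\ge2$, divide $\mathbb T^3$ into $8^n$ closed cubes of side $2^{-n}$, the *cubes of level $n$*. For such a cube $Q$, let $3Q$ be the concentric cube with three times the side. Choose a smooth $\chi_Q:\mathbb T^3\to[0,1]$ equal to $1$ on $Q$ and supported in $3Q$, with $\|\chi_Q\|_{C^r}\le C2^{nr}$. Let
$$V=\sum_Qa_Q\chi_Q,$$
where the $a_Q$ are independent and uniformly distributed on $[-\tau_Q,\tau_Q]$, with $\tau_Q=\tau2^{-n(r+1)}$.

The supports at each level have bounded overlap, so $\|V\|_{C^r}\le C\tau$ for all values of the coefficients. Fix any $\tau>0$ so small that $H-V$ is always admissible. We prove that, almost surely, every $c\in B^2$ is tame for $H-V$. This implies Theorem 2.5.

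The Lagrangian of $H-V$ is $L+V$. From now on, actions and semi-static curves refer to it, and constants do not depend on $c$, $n$ or the coefficients. The numbers $\alpha(c)$ are bounded, and by Lemma 2.2 all semi-static curves satisfy $|\dot\theta|\le R_0$ for some $R_0$.

A *test* consists of a family $\mathcal X$ of curves with $|\dot\theta|\le R_0$ and bounded durations, a pair $(c,e)\in\mathbb R^2\times\mathbb R$, a weight $\mu>0$, and distinct cubes $Q_1,\dots,Q_d$. For $\gamma\in\mathcal X$, put
$$f_V(\gamma)=\mu\int_\gamma(L+V-c\cdot\dot\theta+e)\,dt,\qquad g(\gamma)=\Big(\mu\int_\gamma\chi_{Q_i}\,dt\Big)_{i=1}^d.$$
The test *fails with parameters $(\kappa,\sigma,R)$* if there are $d+1$ curves with $f_V<\inf_{\mathcal X}f_V+\kappa$ whose vectors $g$ span a simplex that lies in $[0,R]^d$ and contains a ball of radius $\sigma$.

**Lemma 6.1.** *The probability of failure is at most $C_d\,(R\kappa/\sigma^2)^d\prod_i\tau_{Q_i}^{-1}$.*

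*Proof.* Failure is an open condition on the coefficients, so it is measurable. Freeze all coefficients except $a=(a_{Q_1},\dots,a_{Q_d})$. Then $f_V=f+a\cdot g$, with $f$ independent of $a$. If $\gamma$ and $\gamma^*$ are within $\kappa$ of the infimum for $a$ and $a^*$ respectively, adding the two inequalities gives
$$(a-a^*)\cdot\big(g(\gamma)-g(\gamma^*)\big)\le2\kappa.$$
This inequality extends to convex combinations. So, if the simplices for $a$ and $a^*$ contain a common ball of radius $\sigma/2$, then $|a-a^*|\le2\kappa/\sigma$.

There is a fixed family of $O((R/\sigma)^d)$ balls of radius $\sigma/2$ such that every ball of radius $\sigma$ in $[0,R]^d$ contains one of them. The failing values of $a$ are therefore covered by $O((R/\sigma)^d)$ sets of diameter at most $2\kappa/\sigma$. Fubini's theorem gives the bound. ∎

### 6.2. Polynomial return times

Put $T_n=2^{(3r+67)n}$.

**Lemma 6.2.** *Almost surely, the following holds for all large $n$. For every $c\in B^2$ there are three cubes $Q_1,Q_2,Q_3$ of level $n$ such that every segment of duration $T_n$ of a $c$-semi-static curve, projected to $\mathbb T^3$, meets $3Q_1\cup3Q_2\cup3Q_3$.*

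*Proof.* Suppose this fails for some $c$ and $n$. Choose inductively such segments $\gamma_0,\dots,\gamma_3$ and cubes $Q_1,Q_2,Q_3$ as follows. Start from any $\gamma_0$. Let $Q_i$ be a cube in which $\gamma_{i-1}$ spends at least the fraction $8^{-n}$ of its time, and let $\gamma_i$ avoid $3Q_1\cup\dots\cup3Q_i$. The three cubes are distinct.

With the weight $\mu=1/T_n$, we have $g(\gamma_3)=0$. The other three vectors form a triangular matrix with diagonal entries at least $8^{-n}$. So the four vectors span a simplex in $[0,1]^3$ of volume at least $2^{-9n}/6$. Its surface area is at most $6$, so it contains a ball of radius $\sigma=2^{-9n}/12$.

Any two points of $M$ are joined by a curve of action at most $C$. Hence semi-static segments have action at most $C$. By closing curves into loops, we also see that every curve has action at least $-C$.

Let $\mathcal X$ be the family of all curves of duration $T_n$ with $|\dot\theta|\le R_0$. Take $e=0$, and replace $c$ by the nearest point of a grid of mesh $1/T_n$. This changes $f_V$ by $O(1/T_n)$, so the resulting test fails with parameters $(C/T_n,\sigma,1)$.

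There are $O(T_n^2)$ grid points and at most $2^{9n}$ triples of cubes. By Lemma 6.1, the probability that one of these tests fails is at most
$$C\,T_n^2\cdot2^{9n}\cdot\big(2^{18n}/T_n\big)^3\cdot2^{3n(r+1)}=C\,2^{-n}.$$
The Borel–Cantelli lemma concludes the proof. ∎

Call a lift to $M$ of a cube $3Q$ of level $n$ a *box of level $n$*. The three cubes of Lemma 6.2 give $24$ boxes.

**Corollary 6.3.** *Almost surely, every $c\in B^2$ has at most $24$ static classes.*

*Proof.* Each static class contains a semi-static curve. Among $25$ classes, two would meet the same box of level $n$, for every large $n$. This is impossible for disjoint compact sets. ∎

### 6.3. Finiteness of connecting orbits

*Proof of Theorem 2.5.* Let $d=9r+211$. Fix $d$ distinct cubes, of any levels, and an integer $R\ge1$. A *test of level $n$* uses these cubes, the weight $\mu=1$, and the following data:

- a pair $(c,e)$ in a grid of mesh $2^{-n}/T_n$, inside a fixed bounded neighborhood of all possible values $(c,\alpha(c))$;
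- the family of curves in $M$ with $|\dot\theta|\le R_0$ and duration in $[2T_n,4T_n]$ that go from one given box of level $n$ to another.

There are $O\big((2^nT_n)^3\,2^{6n}\big)=O(2^{(d-1)n})$ such tests. By Lemma 6.1, each fails with parameters $(R2^{-n},1/R,R)$ with probability $O(2^{-dn})$, where the constant depends on the cubes and on $R$. There are countably many choices of the cubes and of $R$. So, by Borel–Cantelli, the following holds almost surely:

$(*)$ *For every choice of $d$ cubes and of $R$, and for all large $n$, no test of level $n$ fails with parameters $(R2^{-n},1/R,R)$.*

Fix $V$ satisfying $(*)$ and the conclusion of Lemma 6.2, and suppose that some $c\in B^2$ is not tame. By Corollary 6.3 and [K4], infinitely many semi-static curves with distinct images are disjoint from $\mathcal A$. Since the cover is finite, we can choose $24^2d+1$ of them, denoted $\gamma_i$, whose projections to $\mathbb T^3$ come from distinct orbits.

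We first attach a cube to each $\gamma_i$, working in $\mathbb T^3$. The set $\mathcal A$ is invariant under deck translations, so its projection is disjoint from the projected curves. By [K4], each curve visits a compact set disjoint from $\mathcal A$ only during a bounded interval of time. Distinct orbits have distinct velocities at any common point, so their intersections are isolated. Hence a compact arc of $\gamma_i$ meets the other curves in finitely many points.

It follows that $\gamma_i$ has a point outside the closed set $\mathcal A\cup\bigcup_{j\ne i}\gamma_j$. Choose a cube $Q_i$ containing this point, with $3Q_i$ disjoint from that set. Then
$$0<\int_{\gamma_i}\chi_{Q_i}\,dt<\infty,\qquad\int_{\gamma_j}\chi_{Q_i}\,dt=0\quad(j\ne i).\tag{6.1}$$
For large $n$, the integrands vanish outside $[-T_n,T_n]$.

Now return to $M$. By Lemma 6.2, each $\gamma_i$ meets one of the $24$ boxes during $[-2T_n,-T_n]$, and one of them during $[T_n,2T_n]$. Some $d+1$ of the curves use the same pair of boxes. Their segments between these visits belong to a single family $\mathcal X$ of level $n$.

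These segments are almost minimal in $\mathcal X$. Indeed, any curve of $\mathcal X$ can be changed near its two ends, at a cost $O(2^{-n})$, to have the same endpoints as a given one of the segments. Since the $\gamma_i$ are semi-static, each segment has action at most $\inf_{\mathcal X}\mathbb A_c+O(2^{-n})$. Replacing $(c,\alpha(c))$ by the nearest grid point adds another error $O(2^{-n})$.

Use the cubes attached to $d$ of these $d+1$ curves. By (6.1), the vectors $g$ of the segments are $0$ and positive multiples of the $d$ coordinate vectors. The cubes and the multiples come from finite lists that do not depend on $n$. So there is a fixed $R$ such that, for every large $n$, a test of level $n$ with cubes from this list fails with parameters $(R2^{-n},1/R,R)$. This contradicts $(*)$. ∎

## References

[Ar] V. I. Arnold, Instability of dynamical systems with several degrees of freedom, *Soviet Math. Dokl.* 5 (1964), 581–585.

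[Be1] P. Bernard, Connecting orbits of time dependent Lagrangian systems, *Ann. Inst. Fourier* 52 (2002), 1533–1568.

[Be2] P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, *J. Amer. Math. Soc.* 21 (2008), 615–669.

[Be3] P. Bernard, On the Conley decomposition of Mather sets, *Rev. Mat. Iberoam.* 26 (2010), 115–132.

[BC] P. Bernard, G. Contreras, A generic property of families of Lagrangian systems, *Ann. of Math.* 167 (2008), 1099–1108.

[BKZ] P. Bernard, V. Kaloshin, K. Zhang, Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, *Acta Math.* 217 (2016), 1–79.

[Ch1] C.-Q. Cheng, Dynamics around the double resonance, *Cambridge J. Math.* 5 (2017), 153–228.

[Ch2] C.-Q. Cheng, The genericity of Arnold diffusion in nearly integrable Hamiltonian systems, arXiv:1801.02921.

[CX] C.-Q. Cheng, J. Xue, Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom, arXiv:1503.04153.

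[CY] C.-Q. Cheng, J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, *J. Differential Geom.* 67 (2004), 457–517.

[CIS] G. Contreras, R. Iturriaga, H. Sánchez-Morgado, Weak solutions of the Hamilton–Jacobi equation for time periodic Lagrangians, preprint.

[Fa] A. Fathi, Orbites hétéroclines et ensemble de Peierls, *C. R. Acad. Sci. Paris* 326 (1998), 1213–1216.

[Gu] A. Gulkanov, The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom, arXiv:2612.36634.

[HSY] B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992), 217–238.

[KZ] V. Kaloshin, K. Zhang, *Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom*, Ann. of Math. Studies 208, Princeton University Press, 2020; arXiv:1212.1150.

[Mn] R. Mañé, Generic properties and problems of minimizing measures of Lagrangian systems, *Nonlinearity* 9 (1996), 273–310.

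[Mar] J.-P. Marco, Arnold diffusion for cusp-generic nearly integrable convex systems on $\mathbb A^3$, preprint, 2016.

[Ma1] J. Mather, Variational construction of connecting orbits, *Ann. Inst. Fourier* 43 (1993), 1349–1386.

[Ma2] J. Mather, Arnold diffusion. I: Announcement of results, *J. Math. Sci.* 124 (2004), 5275–5289.

[MVV] K. Mulmuley, U. Vazirani, V. Vazirani, Matching is as easy as matrix inversion, *Combinatorica* 7 (1987), 105–113.
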